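\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0.3ex,topsep=0.6ex}
\numberwithin{equation}{section}

\newcommand\rd{\mathrm{d}}
\newcommand\NN{\mathbb{N}}
\newcommand\RR{\mathbb{R}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\ds{\,\frac{\rd s}{s^{5/2}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

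\begin{document}

\title{Coagulation--Fragmentation Systems\\[0.5ex] without Detailed Balance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove global convergence to equilibrium for coagulation--fragmentation equations without detailed balance and without any smallness condition. The coagulation kernels form a convex cone that contains Smoluchowski's Brownian kernel and the kernels $x^\alpha y^\beta+x^\beta y^\alpha$ with $|\alpha|,|\beta|\le9/20$. The fragmentation laws include random scission and a range of power laws. The flow contracts an explicit Hilbert norm, and each mass carries exactly one equilibrium, which attracts every solution of that mass. For the discrete system the convergence is exponential in all polynomially weighted $\ell^1$ spaces. We also show that growth conditions alone cannot give such a theorem: for every positive kernel of at most square-root growth in each variable, a suitable fragmentation law makes the system follow any prescribed finite-dimensional vector field to any accuracy.
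\\[1ex]
\textit{Mathematics Subject Classification (2020):} 34G20, 34D23, 45K05, 47B44, 82C05
\\[1ex]
\textit{Keywords:} coagulation--fragmentation, Brownian kernel, convergence to equilibrium, dissipative operator, Bernstein transform
\end{abstract}

\section{Introduction}

Clusters built from identical units grow when two of them stick together and shrink when one of them breaks up. In the mean-field description, the density $u_n(t)$ of clusters with $n\in\NN$ units obeys the coagulation--fragmentation (C--F) system
\begin{equation}\label{CF}
\begin{split}
u_n'&=-a_nu_n+\sum_{j>n}a_jb_{n,j}u_j
+\frac12\sum_{j<n}k_{n-j,j}(t)u_{n-j}u_j-\sum_{j=1}^\infty k_{n,j}(t)u_nu_j,\\
u_n(0)&=\mathring u_n .
\end{split}
\end{equation}
Here $k_{n,j}$ is the coagulation kernel, $a_j$ is the break-up rate of a $j$-mer, and $b_{n,j}$ is the expected number of $n$-mers among its fragments. The following conditions are in force whenever we discuss \eqref{CF}.

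\begin{assumption}\label{A0}
All coefficients are non-negative, and $k_{n,j}=k_{j,n}$ is continuous in $t\ge0$. We have $a_1=0$, and there are $\bar k,\bar a>0$, $\gamma\in(0,1]$ and $\kappa\in(0,1)$ such that $k_{n,j}(t)\le\bar k(nj)^{1/2}$ for all $n,j,t$ and
\[
\bar a^{-1}j^\gamma\le a_j\le\bar aj,\qquad
\sum_{n<j}nb_{n,j}=j,\qquad \sum_{n<j}n^2b_{n,j}\le\kappa j^2\qquad\text{for }j\ge2.
\]
\end{assumption}

Both mechanisms then preserve the mass $\rho=\sum_nnu_n$, and fragmentation dominates at large sizes. The Cauchy problem has been studied by compactness methods \cite{BC,daCosta} and by semigroup methods. Our starting point is the paper of Kerr and Langer \cite{KL}, who treat multiple fragmentation and time-dependent coagulation in weighted $\ell^1$ spaces. Once global solutions are available, the main question is whether the two mechanisms come into balance. Is there exactly one equilibrium of each mass, and do all solutions of that mass tend to it?

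Most known answers concern binary fragmentation, with rates $F_{n,j}$, under the \emph{detailed balance condition}: $k_{n,j}Q_nQ_j=F_{n,j}Q_{n+j}$ for some positive sequence $Q$. This condition provides an entropy; see \cite{AB,BCP,Carr,Canizo}. It is highly non-generic. For instance, it fails when the Brownian kernel
\begin{equation}\label{Brown}
k_{n,j}=\bigl(n^{1/3}+j^{1/3}\bigr)\bigl(n^{-1/3}+j^{-1/3}\bigr)
\end{equation}
is combined with random scission, in which every bond of a chain breaks at unit rate:
\begin{equation}\label{scission}
a_j=j-1,\qquad b_{n,j}=\frac2{j-1}.
\end{equation}

Without detailed balance, equilibria of the continuous-size equation were constructed by Escobedo, Mischler and Rodriguez Ricard \cite{EMR} and by Lauren\c cot \cite{Lau}. Their fixed point arguments give neither uniqueness nor stability. Convergence was proved by Fournier and Mischler \cite{FM} for small mass, and recently by Bhattacharya and Throm \cite{BT} for small bounded perturbations of constant coagulation and fragmentation kernels. There are also results for explicitly solvable coagulation kernels \cite{DS,DLP}. In the opposite direction, Pego and Vel\'azquez \cite{PV} found periodic solutions of a finite Becker--D\"oring system with atomisation.

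Our main result, Theorem~\ref{main}, answers the question for a large class of non-solvable kernels, for every mass and all initial data. In the example \eqref{Brown}, \eqref{scission} it says that each $\rho>0$ carries exactly one equilibrium $u^\rho$, and that all solutions of mass $\rho$ satisfy
\[
\sum_{n=1}^\infty n^p\,|u_n(t)-u^\rho_n|\le C_{p,\rho}\,e^{-3t/8},\qquad t\ge1,\ p\ge1.
\]
The same holds for all positive combinations of the kernels $n^\alpha j^\beta+n^\beta j^\alpha$ with $|\alpha|,|\beta|\le9/20$. Time-dependent kernels are allowed, as are certain multiple fragmentation laws of any order $\gamma\in(0,1)$. Theorem~\ref{cont} is the counterpart for continuous sizes. Faster growing kernels, such as the shear and free-molecular ones, and superlinear fragmentation rates are not covered.

Theorem~\ref{main} contains a structural hypothesis on the fragmentation law. Theorem~\ref{univ} shows that some such hypothesis is unavoidable. Under Assumption~\ref{A0} alone, \eqref{CF} can imitate any finite-dimensional dynamics, even if the kernel is prescribed to be constant or Brownian.

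In place of an entropy we use a weighted $L^2$ norm of the Bernstein transform of the difference of two solutions. This transform is a standard tool for solvable kernels, where it satisfies a closed equation. See \cite{DLP}, and in particular Ca\~nizo, Lods and Throm \cite{CLT}, who obtain contractions in Laplace-based norms for those kernels. For our kernels the transformed equation contains fractional derivatives. The key observation is that the quadratic forms of these derivatives have a sign, whatever the size of the collision partner.

Section~\ref{S2} introduces the norm and the class of kernels. In Section~\ref{S3} we state and prove two inequalities, one for each mechanism. They are applied to \eqref{CF} in Section~\ref{S4} and to the continuous equation in Section~\ref{S5}. Section~\ref{S6} contains the construction of systems with prescribed dynamics.

\section{Preliminaries}\label{S2}

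\subsection{The Bernstein transform and a Hilbert norm}

For a signed measure $h$ on $(0,\infty)$ let $\|h\|_p=\int x^p\,|h|(\rd x)$. We call $\int x\,h(\rd x)$ the \emph{mass} of $h$. A sequence $(h_n)$ is identified with $\sum_nh_n\delta_n$, and $X_p$ is the space of real sequences with $\|h\|_p<\infty$. The embedding of $X_q$ in $X_p$ is compact for $q>p$. The letters $c$ and $C$ denote positive constants that may change from line to line. Set
\[
e_x(s)=1-e^{-sx},\qquad \hat h(s)=\int e_x(s)\,h(\rd x),\qquad
\langle g,h\rangle_*=\int_0^\infty\hat g\,\hat h\ds ,
\]
and $\|h\|_*^2=\langle h,h\rangle_*$. Scaling and Minkowski's inequality give $\|h\|_*\le C\|h\|_{3/4}$. The derivative of $\hat h$ is the Laplace transform of $x\,h(\rd x)$, so $\hat h=0$ implies $h=0$. We often use the relations
\begin{gather}
e_x+e_y-e_{x+y}=e_xe_y,\label{prod}\\
\int_0^\infty\min\{1,sx\}\min\{1,sy\}\min\{1,sz\}\ds\le4(xyz)^{1/2}.\label{triple}
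\end{gather}
For the second, let $x\le y\le z$ and bound the integral by $x\int_0^\infty\min\{1,sy\}s^{-3/2}\rd s=4xy^{1/2}$. Note that $e_x(s)\le\min\{1,sx\}$.

\subsection{Admissible kernels}

Throughout the paper,
\[
\theta=\frac9{20},\qquad \chi(x)=\min\{x^\theta,x^{-\theta}\}.
\]

\begin{definition}
Let $\cP$ be the set of functions $k(x)=g(x^\theta)$, $x>0$, where $g$ is holomorphic with $\re g\ge0$ on the open right half-plane and real on $(0,\infty)$. A symmetric function $K$ on $(0,\infty)^2$ is an \emph{admissible kernel} if $K(\cdot,y)\in\cP$ for every $y>0$.
\end{definition}

The set $\cP$ is a convex cone that contains $x^\alpha$ for $|\alpha|\le\theta$. Hence all finite sums
\[
K(x,y)=\sum_lc_l\bigl(x^{\alpha_l}y^{\beta_l}+x^{\beta_l}y^{\alpha_l}\bigr),\qquad c_l\ge0,\quad|\alpha_l|,|\beta_l|\le\theta,
\]
are admissible. The Brownian kernel $2+(x/y)^{1/3}+(y/x)^{1/3}$ is of this form. Reciprocals, geometric means and harmonic means of positive admissible kernels are admissible too.

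\begin{lemma}\label{pick}
For $k\in\cP$ the kernel $\bigl(k(x)+k(y)\bigr)/(x^\theta+y^\theta)$ is positive semi-definite. Every admissible kernel $K$ is continuous and satisfies
\begin{equation}\label{Kbounds}
K(1,1)\chi(x)\chi(y)\le K(x,y)\le\frac{K(1,1)}{\chi(x)\chi(y)}.
\end{equation}
\end{lemma}

\begin{proof}
By Pick's theorem (see \cite{AM}), the kernel $\bigl(g(\xi)+\overline{g(\zeta)}\bigr)/(\xi+\bar\zeta)$ is positive semi-definite whenever $g$ is holomorphic with $\re g\ge0$ on the right half-plane. This is the first claim. The $2\times2$ minors give $k(x)\ge\chi(x/y)k(y)$ for all $x,y$. Applying this in each variable of $K$ proves the rest.
\end{proof}

\section{Abstract Dissipativity Results}\label{S3}

\subsection{Two inequalities for Bernstein transforms}

The first theorem is the basis of the paper. In its application to coagulation, $\psi=e_y$ and $k=K(\cdot,y)$, where $y$ is the size of the collision partner.

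\begin{theorem}\label{T1}
Let $\psi:[0,\infty)\to[0,\infty)$ be concave, bounded and Lipschitz, with $\psi(0)=0$. Let $k\in\cP$, and let $h$ be a signed measure with $\|h\|_0+\|h\|_1<\infty$. Then
\begin{equation}\label{key}
\int_0^\infty\psi\,\hat h\,\widehat{kh}\ds\ge0 .
\end{equation}
\end{theorem}

The second theorem concerns power-law fragmentation, which acts on test functions by
\begin{equation}\label{Lambda}
\Lambda\varphi(x)=x^\gamma\Bigl((\nu+2)\int_0^1\varphi(zx)z^\nu\,\rd z-\varphi(x)\Bigr).
\end{equation}
We write $\Phi_h(s)=\int\Lambda\varphi\,\rd h$ with $\varphi(x)=e_x(s)$.

\begin{theorem}\label{T2}
Let $\frac12<\gamma\le1$ and $\nu>-\frac12$. There is $c_0>0$ such that every signed measure $h$ with zero mass and $\|h\|_0+\|h\|_2<\infty$ satisfies
\[
\int_0^\infty\hat h\,\Phi_h\ds\le-c_0\int_0^\infty s^{-\gamma}\,\hat h^2\ds .
\]
\end{theorem}

\begin{remark}
The exponent $9/20$ is close to the limit of Theorem~\ref{T1}, which is false for $k(x)=x^\alpha$ with $\alpha>\frac12$. Indeed, let $\psi=\min\{1,s\}$ and $W(x,y)=\int\psi e_xe_ys^{-5/2}\rd s$. As $x\to0$ we have $W(x,1)\ge cx$ and $W(x,x)\le Cx^{3/2}$. So a $2\times2$ minor of $(x^\alpha+y^\alpha)W(x,y)$ is negative.\hfill$\lozenge$
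\end{remark}

\subsection{Proof of Theorem~\ref{T1}}

Define $c_l>0$ by $(1-z)^{-1-\theta}=1+\sum_{l\ge1}c_lz^l$, so that $c_1=1+\theta$. We first express multiplication by $x^\theta$ in terms of the transform.

\begin{lemma}\label{expand}
Let $h$ be a finite linear combination of Dirac measures and $v=\hat h$. Then
\begin{equation}\label{expansion}
\frac{\Gamma(1-\theta)}\theta\,\widehat{x^\theta h}(s)
=\frac{v(s)}{\theta s^\theta}+\int_0^s\frac{v(r)}{r^{1+\theta}}\,\rd r
+\sum_{l\ge1}c_ls^l\int_s^\infty\frac{v(s)-v(r)}{r^{1+\theta+l}}\,\rd r .
\end{equation}
Moreover, the function
\[
d(a)=\frac1\theta+1+\sum_{l\ge2}c_l\Bigl(\frac1{l+\theta}-\frac1{l-a}\Bigr),\qquad0<a<1-\theta,
\]
satisfies $d(1/40)>2.35$ and $d(21/40)>1.44$.
\end{lemma}

\begin{proof}
For $0<p<1$ we have
\begin{equation}\label{power}
\int_0^\infty e_x(r)r^{-1-p}\,\rd r=\frac{\Gamma(1-p)}p\,x^p .
\end{equation}
Since $e_x(s)e_x(r)=e_x(s)+e_x(r)-e_x(s+r)$, the left-hand side of \eqref{expansion} equals
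\[
\int_0^\infty\frac{v(r)}{r^{1+\theta}}\,\rd r+\int_s^\infty\frac{v(s)-v(r)}{(r-s)^{1+\theta}}\,\rd r .
\]
Both integrals converge absolutely, because $v$ is bounded and Lipschitz with $v(0)=0$. Expanding $(r-s)^{-1-\theta}$ in powers of $s/r$ gives \eqref{expansion}.

For $h=\delta_x$ each term in \eqref{expansion} has a sign that does not depend on $x$. We may therefore integrate the identity against $p\,x^{-1-p}\rd x/\Gamma(1-p)$ with $p=\theta+a$. The transform of this measure is $s^p$. At $s=1$ we obtain
\[
\Bigl(\frac1\theta+\frac1a\Bigr)\frac{\Gamma(1-\theta)\Gamma(1-a)}{\Gamma(1-\theta-a)}
=d(a)+\frac1a-\frac{1+\theta}{1-a}.
\]
By Euler's product formula and the bound $(l-\theta)(l-a)\ge l(l-1)$ for $l\ge2$,
\[
\frac{\Gamma(1-\theta)\Gamma(1-a)}{\Gamma(1-\theta-a)}
=\prod_{l\ge1}\Bigl(1-\frac{\theta a}{(l-\theta)(l-a)}\Bigr)
\ge\frac{1-\theta-a}{(1-\theta)(1-a)}\,(1-\theta a).
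\]
Hence $d(1/40)>40.871-40+1.487$ and $d(21/40)>0.301-1.905+3.052$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
\emph{Step 1: reductions.} Let $W(x,y)=\int_0^\infty\psi e_xe_ys^{-5/2}\rd s$. By \eqref{triple} and the bound $k\le k(1)/\chi$, the continuous kernel $\frac12(k(x)+k(y))W(x,y)$ is at most $C(1+x)(1+y)$. Its integral against $h\otimes h$ is the left-hand side of \eqref{key}. So it suffices to show that this kernel is positive semi-definite, that is, to consider finite combinations of Dirac measures.

By Lemma~\ref{pick} and the Schur product theorem we may take $k(x)=x^\theta$. Further, $\psi(s)=\int\min\{s,r\}\,\mu(\rd r)$ with $\mu=-\psi''\ge0$. By linearity and scaling we may take $\psi(s)=\min\{s,1\}$.

\emph{Step 2: logarithmic variables.} Let $v=\hat h$ and $s=e^t$. Put $a=1/40$ for $t<0$ and $a=21/40$ for $t>0$, so that $s^{-2a}=\psi(s)s^{\theta-3/2}$. Define continuous functions of $t$ by
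\[
\phi=s^{-a-\theta}v(s),\qquad z=s^{-a}\int_0^s\frac{v(r)}{r^{1+\theta}}\,\rd r,\qquad
y_l=s^{l-a}\int_s^\infty\frac{v(r)}{r^{1+\theta+l}}\,\rd r .
\]
They decay exponentially as $t\to\pm\infty$, since $|v(s)|\le C\min\{1,s\}$. By \eqref{expansion}, the left-hand side of \eqref{key} is a positive multiple of
\[
I=\int_\RR\Bigl(\frac{\phi^2}\theta+\phi z\Bigr)\rd t+\sum_{l\ge1}c_l\int_\RR\Bigl(\frac{\phi^2}{l+\theta}-\phi y_l\Bigr)\rd t .
\]
Sum and integral may be interchanged because the series of absolute values in \eqref{expansion} is bounded uniformly in $s$, and $\psi|v|s^{-5/2}$ is integrable.

For $t\ne0$ we have $z'=\phi-az$ and $y_l'=(l-a)y_l-\phi$. Multiplying by $z$ and $y_l$ respectively, we find
\begin{equation}\label{ids}
\int_\RR\phi z\,\rd t=\int_\RR az^2\,\rd t,\qquad\int_\RR\phi y_l\,\rd t=\int_\RR(l-a)y_l^2\,\rd t .
\end{equation}
In particular $\int\phi y_l=\int\bigl(2\phi y_l-(l-a)y_l^2\bigr)\le\int\phi^2/(l-a)$. We use this for $l\ge2$ and write $y=y_1$. With \eqref{ids} it follows that
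\begin{equation}\label{lower}
\begin{split}
I&\ge\int_\RR\bigl(d(a)\phi^2+\phi z-1.45\,\phi y\bigr)\rd t\\
&=\int_\RR\bigl(d(a)\phi^2-1.85\,\phi y+0.4(1-a)y^2+az^2\bigr)\rd t .
\end{split}
\end{equation}

\emph{Step 3: a correction on the half-line.} Since $(z+y)'=(1-a)y-az$,
\[
\int_0^\infty\bigl((1-a)y^2+(1-2a)yz-az^2\bigr)\rd t=-\tfrac12\bigl(z(0)+y(0)\bigr)^2\le0 .
\]
We add $0.9$ times this integral to the right-hand side of \eqref{lower} and apply Lemma~\ref{expand}:
\begin{align*}
I&\ge\int_{-\infty}^0\bigl(2.35\,\phi^2-1.85\,\phi y+0.39\,y^2+0.025\,z^2\bigr)\rd t\\
&\quad+\int_0^\infty\bigl(1.44\,\phi^2-1.85\,\phi y+0.6175\,y^2-0.045\,yz+0.0525\,z^2\bigr)\rd t .
\end{align*}
Both integrands are non-negative, because
\[
\frac{1.85^2}{4\cdot2.35}<0.365<0.39,\qquad
\frac{1.85^2}{4\cdot1.44}+\frac{0.045^2}{4\cdot0.0525}<0.604<0.6175 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}

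Let $\cM f(q)=\int_0^\infty f(s)s^{-1-q}\rd s$, and let $q=p+i\tau$ with $p=\frac34-\frac\gamma2$. Then $0<p<1<p+\gamma\le\frac54$. We have $|\Phi_h|\le C\min\{1,s\}$ and, since $h$ has zero mass, $|\hat h|\le C\min\{1,s^2\}$.

The function $-\Gamma(-\zeta)x^\zeta$ equals $\cM e_x(\zeta)$ for $0<\re\zeta<1$, and equals $\cM(e_x-sx)(\zeta)$ for $1<\re\zeta<2$. With $H=\int x^{q+\gamma}h(\rd x)$ we therefore get
\[
\cM\hat h(q+\gamma)=-\Gamma(-q-\gamma)H,\qquad
\cM\Phi_h(q)=-\Gamma(-q)\frac{1-q}{q+\nu+1}H .
\]
Thus $\cM\Phi_h(q)=-m(q)\,\cM\hat h(q+\gamma)$, where
\[
m(q)=\frac{\Gamma(2-q)}{\Gamma(2-q-\gamma)}\cdot\frac{(q+\gamma)(q+\gamma-1)}{q(q+\nu+1)} .
\]
Since $2p+\gamma=\frac32$, Parseval's formula gives
\begin{align*}
\int_0^\infty\hat h\,\Phi_h\ds&=-\frac1{2\pi}\int_\RR\re m(q)\,|\cM\hat h(q+\gamma)|^2\,\rd\tau,\\
\int_0^\infty s^{-\gamma}\hat h^2\ds&=\frac1{2\pi}\int_\RR|\cM\hat h(q+\gamma)|^2\,\rd\tau .
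\end{align*}
It remains to prove that $\inf_\tau\re m(q)>0$.

Clearly $m(p)>0$, and by symmetry we may assume $\tau>0$. Put $A(x)=\arctan(x/\tau)$ and $w=2-q-\gamma$. The quotient of Gamma functions has the argument $\int_0^\gamma\operatorname{Im}(\Gamma'/\Gamma)(w+r)\,\rd r$. The integrand is negative, and its integral over $(0,1)$ is $\arg w$. So this argument lies in $[A(2-p-\gamma)-\frac\pi2,\,0]$. The rational factor of $m$ has the argument
\[
A(p)+A(p+\nu+1)-A(p+\gamma)-A(p+\gamma-1).
\]
The sum of the two arguments is at most $A(p+\nu+1)<\frac\pi2$, and it is at least
\[
-\tfrac\pi2+A(2-p-\gamma)+A(p+\nu+1)-A(p+\gamma)>-\tfrac\pi2 .
\]
Here we used that $A$ is strictly increasing and subadditive, and that $3-\gamma+\nu>p+\gamma$. Hence $\re m(q)>0$.

Finally, let $\tau\to\infty$. If $\gamma<1$, then $\re m(q)\sim\tau^\gamma\cos(\pi\gamma/2)$. If $\gamma=1$, then $m(q)=(1-q^2)/(q+\nu+1)$ and $\re m(q)\to\nu+1-p>0$. So the infimum is positive.\qed

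\section{The Coagulation--Fragmentation System}\label{S4}

\subsection{Setting of the Problem}

We write \eqref{CF} as $u'=Gu+\cK(t,u)$, where $G$ collects the linear terms and $\cK$ the quadratic ones. By Assumption~\ref{A0}, both are continuous and bounded on bounded sets as maps from $X_{p+1}$ to $X_p$, for every $p\ge1$. Their action on a test sequence $\varphi$ is
\begin{equation}\label{weak}
\begin{gathered}
\sum_n\varphi_n[Gf]_n=\sum_j(L\varphi)_jf_j,\qquad
(L\varphi)_j=a_j\sum_{n<j}nb_{n,j}\Bigl(\frac{\varphi_n}n-\frac{\varphi_j}j\Bigr),\\
\sum_n\varphi_n[\cK(t,f)]_n=\frac12\sum_{n,j}k_{n,j}(t)(\varphi_{n+j}-\varphi_n-\varphi_j)f_nf_j .
\end{gathered}
\end{equation}

\subsubsection{The Fragmentation Operator}

For a continuous function $\eta:(0,\infty)\to(0,\infty)$ set $\cD_\eta(h)=\int_0^\infty\eta\,\hat h^2s^{-5/2}\rd s$.

\begin{assumption}\label{AF}
There is such a function $\eta$ with $\langle h,Gh\rangle_*\le-\cD_\eta(h)$ for all finitely supported sequences $h$ of zero mass.\hfill$\lozenge$
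\end{assumption}

By density and Fatou's lemma, the inequality extends to all $h\in X_2$ of zero mass. The assumption involves neither the coagulation kernel nor the mass. Examples are given in Proposition~\ref{examples}.

\subsubsection{The Coagulation Operator}

\begin{assumption}\label{AK}
For each $t\ge0$ there is an admissible kernel $K_t$ with $k_{n,j}(t)=K_t(n,j)$.\hfill$\lozenge$
\end{assumption}

In view of \eqref{Kbounds}, the bound on $k_{n,j}$ in Assumption~\ref{A0} then only asks that $k_{1,1}$ be bounded.

\begin{proposition}\label{monotone}
Under Assumption~\ref{AK}, all non-negative $f,g\in X_2$ satisfy
\[
\bigl\langle f-g,\ \cK(t,f)-\cK(t,g)\bigr\rangle_*\le0 .
\]
\end{proposition}

\begin{proof}
Let $h=f-g$ and $\bar f=\frac12(f+g)$. By \eqref{weak}, \eqref{prod} and symmetry, the transform of $\cK(t,f)-\cK(t,g)$ is $-\sum_{n,j}k_{n,j}e_ne_jh_n\bar f_j$. The inner product is therefore
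\[
-\sum_j\bar f_j\int_0^\infty e_j\,\hat h\,\widehat{K_t(\cdot,j)h}\ds ,
\]
where \eqref{triple} justifies the interchange. Each integral is non-negative by Theorem~\ref{T1}.
\end{proof}

\subsubsection{Sufficient Conditions}

\begin{proposition}\label{examples}
The following fragmentation laws satisfy Assumptions~\ref{A0} and~\ref{AF}. So does every finite positive linear combination of the corresponding operators $G$.
\begin{enumerate}
\item Random scission \eqref{scission}, with $\eta=3/8$.
\item Uniform binary fragmentation with $a_j=(j-1)j^{\gamma-1}$ and $b_{n,j}=2/(j-1)$, where $11/20\le\gamma\le1$.
\item Multiple scission of order $\gamma\in(0,1)$, with $\eta=(3/8)^\gamma$. Here a chain is hit by events of strength $r>0$ at the rate $\mu(\rd r)=\gamma r^{-1-\gamma}\rd r/\Gamma(1-\gamma)$, and such an event cuts each bond independently with probability $1-e^{-r}$. Explicitly, $a_j=(j-1)^\gamma$ and
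\[
a_jb_{n,j}=2\bigl(n^\gamma-(n-1)^\gamma\bigr)+(j-n-1)\bigl(2n^\gamma-(n-1)^\gamma-(n+1)^\gamma\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In (i) and (ii) we have $\sum_nn^2b_{n,j}=j(2j-1)/3$, so Assumption~\ref{A0} holds with $\kappa=2/3$. For $\varphi_n=e_n(s)$, summing a geometric series gives
\begin{equation}\label{Le}
(L\varphi)_j=j^{\gamma-1}\bigl(j+je^{-sj}-\coth(s/2)\,e_j(s)\bigr).
\end{equation}
Let $h$ be finitely supported with zero mass.

(i) Here $\gamma=1$, so $\widehat{Gh}=\hat h'-\coth(s/2)\hat h$. Integration by parts yields
\[
\langle h,Gh\rangle_*=-\int_0^\infty\Bigl(\coth\frac s2-\frac5{4s}\Bigr)\hat h^2\ds\le-\frac38\|h\|_*^2,
\]
since $\coth(s/2)\ge\max\{1,2/s\}\ge\frac38+\frac5{4s}$.

(ii) For $\nu=0$, the operator \eqref{Lambda} applied to $x\mapsto e_x(s)$ gives \eqref{Le} with $2/s$ in place of $\coth(s/2)$. Hence
\[
\widehat{Gh}=\Phi_h-\psi\,\widehat{x^{\gamma-1}h},\qquad\psi(s)=\coth\frac s2-\frac2s .
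\]
The function $\psi$ is non-negative, bounded and Lipschitz, and it vanishes at $0$. Its concavity is the classical inequality $x^3\cosh x\le\sinh^3x$, which follows by comparing Taylor coefficients. Since $x^{\gamma-1}\in\cP$, Theorems~\ref{T1} and~\ref{T2} give Assumption~\ref{AF} with $\eta=c_0s^{-\gamma}$.

(iii) Let $G_1$ be the operator in (i). The operator $e^{rG_1}$ cuts each bond independently with probability $1-\zeta$, where $\zeta=e^{-r}$. The expected number of $n$-mers that it produces from a $j$-mer, $n<j$, is $\zeta^{n-1}(1-\zeta)\bigl(2+(j-n-1)(1-\zeta)\bigr)$. On finitely supported sequences we have $G=\int(e^{rG_1}-I)\mu(\rd r)$, and \eqref{power} gives the stated coefficients. By (i), $\|e^{rG_1}h\|_*\le e^{-3r/8}\|h\|_*$. Therefore
\[
\langle h,Gh\rangle_*\le-\|h\|_*^2\int(1-e^{-3r/8})\,\mu(\rd r)=-(3/8)^\gamma\|h\|_*^2 .
\]
A cut chosen at random among those made in one event is uniformly distributed over the bonds, and the other cuts only decrease the sum of the squared sizes. So $\kappa=2/3$ again.

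Both assumptions are clearly preserved under positive linear combinations.
\end{proof}

\begin{remark}
In (i) and (ii) the rate $F_{n,j}=2(n+j)^{\gamma-1}$ depends only on $n+j$. Detailed balance would give $k_{1,3}Q_1Q_3=k_{2,2}Q_2^2$, $k_{2,3}Q_2Q_3=k_{1,4}Q_1Q_4$ and $k_{2,4}Q_2Q_4=k_{3,3}Q_3^2$. Multiplying these, we would get $k_{1,3}k_{2,3}k_{2,4}=k_{2,2}k_{1,4}k_{3,3}$. For the Brownian kernel the two sides are $67.36\ldots$ and $67.47\ldots$, so detailed balance fails.\hfill$\lozenge$
\end{remark}

\subsection{Global Convergence to Equilibrium}

\begin{definition}
A \emph{solution of mass $\rho$} is a non-negative $u\in C([0,\infty),X_1)$ such that $\|u(t)\|_1=\rho$ for all $t$, each $\sum_{j>n}a_jb_{n,j}u_j$ is integrable on bounded intervals, and each equation in \eqref{CF} holds in integrated form. An \emph{equilibrium} is a constant solution.
\end{definition}

We can now state the main theorem. It requires nothing of the initial data beyond finite mass.

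\begin{theorem}\label{main}
Let Assumptions~\ref{A0}, \ref{AF} and~\ref{AK} hold, and let $\rho>0$ and $p\ge1$.
\begin{enumerate}
\item Every non-negative $\mathring u\in X_1$ of mass $\rho$ is the initial value of exactly one solution of mass $\rho$.
\item For any two solutions $u,v$ of mass $\rho$, the distance $\|u(t)-v(t)\|_*$ is non-increasing. Moreover, there are $C,\lambda>0$, independent of $u$ and $v$, such that
\begin{equation}\label{decay}
\|u(t)-v(t)\|_p\le Ce^{-\lambda t},\qquad t\ge1 .
\end{equation}
\item If $\eta$ in Assumption~\ref{AF} is constant, then \eqref{decay} holds with $\lambda=\eta$, whatever the mass and the kernel.
\item If $k_{n,j}$ does not depend on $t$, there is exactly one equilibrium of mass $\rho$. If $k_{n,j}$ is $T$-periodic in $t$, there is exactly one $T$-periodic solution of mass $\rho$. In both cases this solution has finite moments of all orders and attracts all solutions of mass $\rho$ as in \eqref{decay}.
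\end{enumerate}
\end{theorem}

\subsubsection{Moments and Existence}

The two lemmas of this subsection use only Assumption~\ref{A0}. The first adapts da Costa's argument for the creation of moments \cite{daCosta}. The second uses truncation, as in \cite{BC}.

\begin{lemma}\label{moments}
Let $u$ be a solution of mass $\rho$ and let $p>1$. Then $u\in C^1((0,\infty),X_p)$ and
\[
\|u(t)\|_p\le C\bigl(1+t^{-(p-1)/\gamma}\bigr),
\]
where $C$ depends only on $p$, $\rho$ and the constants in Assumption~\ref{A0}. If $\mathring u$ is finitely supported, then $u\in C^1([0,\infty),X_p)$.
\end{lemma}

\begin{proof}
Jensen's inequality for the probability weights $nb_{n,j}/j$ gives, for $j\ge2$,
\begin{equation}\label{jensen}
\sum_nn^qb_{n,j}\ge\kappa^{q-1}j^q\quad(q<1),\qquad
\sum_nn^qb_{n,j}\le\kappa^{\min\{1,q-1\}}j^q\quad(q>1).
\end{equation}
The equation can be tested, as in \eqref{weak}, with finitely supported sequences. Since the mass is constant, we may add any multiple of $(n)_{n\in\NN}$ to such a sequence.

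First let $q=1-\gamma/2$ and $\varphi_n=n(n^{q-1}-R^{q-1})_+$. Then $L\varphi\ge0$, and $(L\varphi)_j\ge cj^{q+\gamma}$ for $2\le j\le R$. Also $|\varphi_{n+j}-\varphi_n-\varphi_j|\le2\min\{n,j\}$, so the coagulation term is bounded by $\bar k\rho^2$. Letting $R\to\infty$ shows that $\|u\|_{1+\gamma/2}$ is integrable on bounded intervals.

Next let $\varphi_n=n\min\{n,R\}^{p-1}$. Then $L\varphi\le0$, and $(L\varphi)_j\le-cj^{p+\gamma}$ for $2\le j\le R$. For $j\le n$ we have $\varphi_{n+j}-\varphi_n\le2^p(j/n)\varphi_n$ and $k_{n,j}\le\bar kn$. So the coagulation term is at most $2^p\bar k\rho\sum_n\varphi_nu_n$. If $\|u(t_0)\|_p<\infty$, Gr\"onwall's inequality and the limit $R\to\infty$ show that $\|u\|_p$ is locally bounded and $\|u\|_{p+\gamma}$ is locally integrable on $[t_0,\infty)$.

By induction, all moments are locally bounded on $(0,\infty)$, and on $[0,\infty)$ for finitely supported data. By interpolation $u$ is continuous there in every $X_p$, and by the equation it is $C^1$. The same estimates with $\varphi_n=n^p$ now give
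\begin{equation}\label{Mp}
\frac{\rd}{\rd t}\|u\|_p\le2^p\bar k\rho\|u\|_p-\bigl(1-\kappa^{\min\{1,p-1\}}\bigr)\sum_ja_jj^pu_j .
\end{equation}
By H\"older's inequality the last sum is at least $c\|u\|_p^{1+\gamma/(p-1)}-C$. The bound follows by comparison.
\end{proof}

\begin{lemma}\label{exist}
Every non-negative $\mathring u\in X_1$ of mass $\rho$ is the initial value of a solution of mass $\rho$.
\end{lemma}

\begin{proof}
Replace $k_{n,j}$ by $0$ for $n+j>N$, and move the mass that $\mathring u$ has above size $N$ to the monomers. The resulting finite system has a global non-negative solution $u^N$ of mass $\rho$. By Lemma~\ref{moments}, $u^N$ is bounded in $X_3$ and $(u^N)'$ is bounded in $X_2$ on $[t_0,\infty)$, uniformly in $N$, for each $t_0>0$. A subsequence converges in $X_2$, locally uniformly on $(0,\infty)$. The limit $u$ has mass $\rho$ and satisfies the equations for $t>0$.

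The bound $u_n(t)\ge\mathring u_ne^{-(a_n+\bar kn\rho)t}$ is inherited from $u^N$. Hence
\[
\|u(t)-\mathring u\|_1=2\sum_nn\bigl(\mathring u_n-u_n(t)\bigr)_+\to0\qquad\text{as }t\to0 .
\]
By monotone convergence the integrated equations hold down to $t=0$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{main}}

The norm $\|\cdot\|_*$ is very weak. To obtain decay in $X_p$ we use that fragmentation damps large sizes, so that only a compact remainder has to be controlled. Splittings of this kind are familiar from kinetic theory; see \cite{GMM}.

\begin{lemma}\label{interp}
Let $p>1$ and $\varepsilon>0$, and let $\eta$ be continuous and positive. There is $C$ such that $\|h\|_1\le\varepsilon\|h\|_p+C\cD_\eta(h)^{1/2}$ for all $h\in X_p$.
\end{lemma}

\begin{proof}
Otherwise there are $h^m$ with $\|h^m\|_1=1$, $\|h^m\|_p\le1/\varepsilon$ and $\cD_\eta(h^m)\to0$. A subsequence converges in $X_1$ to some $h\ne0$. Fatou's lemma gives $\hat h=0$, a contradiction.
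\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $p\ge2$. Let $u,v$ be solutions of mass $\rho$, and set $h=u-v$ and $\bar u=\frac12(u+v)$. Lemma~\ref{moments}, Assumption~\ref{AF} and Proposition~\ref{monotone} give
\begin{equation}\label{energy}
\frac{\rd}{\rd t}\|h\|_*^2\le-2\cD_\eta(h),\qquad t>0 .
\end{equation}
Since $\|\cdot\|_*\le C\|\cdot\|_1$ on sequences, $\|h\|_*$ is continuous at $t=0$. This proves the first claim in (ii) and, together with Lemma~\ref{exist}, also (i).

Now use \eqref{weak} with $\varphi_n=n^p\sgn h_n$. For almost all $t\ge1$,
\[
\frac{\rd}{\rd t}\|h\|_p\le-(1-\kappa)\sum_na_nn^p|h_n|+\sum_{n,j}k_{n,j}\bigl((n+j)^p-n^p+j^p\bigr)|h_n|\bar u_j .
\]
The bracket is at most $Cn^{p-1}j^p$, so the double sum is at most $C\|h\|_p$ by Lemma~\ref{moments}. Let $A>0$. As $a_n\to\infty$, the right-hand side is at most $-(A+1)\|h\|_p+C\|h\|_1$, with $C$ depending on $A$. Lemma~\ref{interp} then yields
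\begin{equation}\label{strong}
\frac{\rd}{\rd t}\|h\|_p\le-A\|h\|_p+C_A\cD_\eta(h)^{1/2}.
\end{equation}
Take $A=1$ and $E=\|h\|_p^2+C_1^2\|h\|_*^2$. By \eqref{energy} and \eqref{strong}, $E'\le-\|h\|_p^2\le-2\lambda E$ for some $\lambda>0$. Lemma~\ref{moments} bounds $E(1)$ independently of $u$ and $v$, and \eqref{decay} follows.

If $\eta$ is constant, \eqref{energy} gives $\cD_\eta(h)^{1/2}\le Ce^{-\eta t}$. Then \eqref{strong} with $A>\eta$ proves (iii).

For (iv), let $k_{n,j}$ be $T$-periodic and let $u$ be a solution of mass $\rho$. Then $u(\cdot+T)$ is one too. By \eqref{decay}, $u(\cdot+mT)$ converges in $X_p$ as $m\to\infty$, uniformly on $[0,\infty)$. The limit is a $T$-periodic solution of mass $\rho$. It is the only one by \eqref{decay}, and its moments are finite by Lemma~\ref{moments}. If $k_{n,j}$ does not depend on $t$, every time translate of the $1$-periodic solution is again a $1$-periodic solution. Hence that solution is constant.
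\end{proof}

\section{The Continuous Equation}\label{S5}

With $\Lambda$ from \eqref{Lambda}, set
\[
\cQ(f,\varphi)=\frac12\iint K(x,y)\bigl(\varphi(x+y)-\varphi(x)-\varphi(y)\bigr)f(\rd x)f(\rd y)+\int\Lambda\varphi\,\rd f .
\]
This corresponds to the break-up rate $x^\gamma$ and the daughter distribution $b(x,y)=(\nu+2)x^\nu y^{-\nu-1}$. A \emph{solution of mass $\rho$} is now a vaguely continuous family $(f_t)_{t\ge0}$ of non-negative measures of mass $\rho$ such that $\|f_t\|_0+\|f_t\|_2$ is bounded on bounded intervals and
\begin{equation}\label{CCF}
\int\varphi\,\rd f_t=\int\varphi\,\rd f_0+\int_0^t\cQ(f_r,\varphi)\,\rd r\qquad\text{for }\varphi(x)=e_x(s),\ s>0 .
\end{equation}
Every mass-conserving weak solution in the usual sense with these moment bounds is of this kind.

\begin{theorem}\label{cont}
Let $K\not\equiv0$ be admissible, $\frac12<\gamma\le1$, $\nu>-\frac12$ and $\rho>0$.
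\begin{enumerate}
\item Every non-negative measure $f_0$ of mass $\rho$ with $\|f_0\|_0+\|f_0\|_2<\infty$ is the initial value of exactly one solution. The $\|\cdot\|_*$-distance between two solutions of mass $\rho$ is non-increasing.
\item There is exactly one constant solution $f^\rho$ of mass $\rho$. For every solution of mass $\rho$, the measures $xf_t(\rd x)$ converge weakly to $xf^\rho(\rd x)$ as $t\to\infty$.
\item Suppose that $K-K_0$ is admissible for some constant $K_0>0$, as it is for the Brownian kernel. Then there is $\lambda>0$ such that $\|f_t-f^\rho\|_*\le e^{-\lambda t}\|f_0-f^\rho\|_*$ for all solutions of mass $\rho$.
\end{enumerate}
\end{theorem}

In particular, for these $\gamma,\nu$ and $0\le\alpha\le\beta\le9/20$, the theorem gives uniqueness and global stability of the stationary solutions for $x^\alpha y^\beta+x^\beta y^\alpha$ constructed in \cite{Lau}. They have the required moments by \cite[Theorem~1.1 and Proposition~1.2]{Lau}.

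\begin{proof}
\emph{Step 1: contraction.} Let $f,g$ be solutions of mass $\rho$, and set $h=f-g$ and $\bar f=\frac12(f+g)$. As in Proposition~\ref{monotone},
\[
\partial_t\hat h=-\int e_y\,\widehat{K(\cdot,y)h}\;\bar f(\rd y)+\Phi_h .
\]
Multiply by $2\hat hs^{-5/2}$ and integrate in $s$ and $t$. All integrals converge absolutely, by \eqref{triple}, \eqref{Kbounds} and the bound $|\hat h|+|\Phi_h|\le C\min\{1,s\}$. Theorems~\ref{T1} and~\ref{T2} give, for $t_1<t_2$,
\begin{equation}\label{cenergy}
\|h_{t_2}\|_*^2+2\int_{t_1}^{t_2}\cD_\eta(h_t)\,\rd t\le\|h_{t_1}\|_*^2,\qquad\eta(s)=c_0s^{-\gamma}.
\end{equation}
This proves the monotonicity and both uniqueness statements.

\emph{Step 2: convergence.} Suppose that $g=f^\rho$ is a constant solution. By \eqref{cenergy}, $t\mapsto\hat h_t(s)$ belongs to $L^2(0,\infty)$ for almost every $s$. Coagulation decreases $\hat f_t$, so
\[
\partial_t\hat h_t(s)\le\Phi_{f_t}(s)\le C\int x^\gamma\min\{1,sx\}\,f_t(\rd x)\le Cs^{1-\gamma}\rho .
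\]
A square integrable function whose derivative is bounded above tends to zero. Thus $\hat f_t(s)\to\hat f^\rho(s)$ for almost every $s$. These functions are concave and differentiable, so they and their derivatives converge for all $s>0$. The continuity theorem for Laplace transforms gives the convergence in (ii).

In the situation of (iii), apply Theorem~\ref{T1} to $K-K_0$ and keep the contribution of $K_0$. Then \eqref{cenergy} holds with $\eta(s)=c_0s^{-\gamma}+\frac12K_0\hat f^\rho(s)$, and we can take $\lambda=\inf\eta>0$.

\emph{Step 3: approximation.} It remains to prove existence. We combine a discretisation of fixed pivot type \cite{KR} with moment estimates in the spirit of \cite{EMR,Lau}. For small $\varepsilon>0$ take the nodes $x_i=\varepsilon(1+\varepsilon)^i$, $0\le i\le N$, with $x_N\ge1/\varepsilon$. Let $\Pi\varphi$ be the continuous function that agrees with $\varphi$ at the nodes, is affine between them, and is proportional to $x$ on $(0,x_0]$ and on $[x_N,\infty)$.

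For measures on the nodes, the equations $\frac{\rd}{\rd t}\int\varphi\,\rd f=\cQ(f,\Pi\varphi)$ form a finite system. We choose the initial value for which $\int\varphi\,\rd f=\int\Pi\varphi\,\rd f_0$. The operator $\Pi$ is positive and fixes the function $x$, so the system preserves the simplex of non-negative measures of mass $\rho$. It therefore has global solutions and, by Brouwer's theorem, an equilibrium.

Write $M_p=\|f\|_p$ and $J=\int\chi\,\rd f\le M_0$. The constants below do not depend on $\varepsilon$. For $\varphi=1$ the coagulation term is non-positive, so
\begin{equation}\label{M0}
M_0'\le CM_\gamma\le C(M_0+\rho).
\end{equation}
For $\varphi=x^2$ we have $\Pi\varphi\le(1+\varepsilon)x^2+\varepsilon x$, and $\Pi\varphi(x+y)-x^2-y^2\le8xy$ for nodes $x,y$. Moreover $x/\chi\le\chi+x^{3/2}$, $M_{3/2}^2\le\rho M_2$ and $M_{2+\gamma}\ge\rho^{-\gamma}M_2^{1+\gamma}$. With \eqref{Kbounds} this gives
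\begin{equation}\label{M2}
M_2'\le C(1+J^2+M_2)-cM_2^{1+\gamma}.
\end{equation}
Hence $M_0+M_2$ is bounded on bounded time intervals.

At an equilibrium, \eqref{M2} gives $M_2\le C(1+J^2)$. H\"older's inequality and $x^{3/2}\chi^{-1/2}\le x+x^2$ give $\rho^3\le J(\rho+M_2)^2$. Thus $J\ge c$. Now take $\varphi=(x^{-1/2}-1)_+$. The function $\Pi\varphi$ is non-increasing on $[x_0,\infty)$ and at most $2x^{-1/2}$. For nodes $x,y$ it follows that $\Pi\varphi(x+y)-\varphi(x)-\varphi(y)\le-\frac12(\varphi(x)+\varphi(y))$. Using \eqref{Kbounds} and $\nu>-\frac12$ we obtain
\[
\tfrac12K(1,1)\,J\int\chi\varphi\,\rd f\le CM_{\gamma-1/2}\le CM_0^{3/2-\gamma}.
\]
Since $\chi\varphi\ge\frac12$ on $(0,\frac14]$, we get $M_0\le4\rho+CM_0^{3/2-\gamma}$. As $\gamma>\frac12$, this bounds $M_0$, and hence $M_2$, at the equilibria.

\emph{Step 4: passage to the limit.} For Lipschitz $\varphi$ with $\varphi(0)=0$ we have
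\[
|\cQ(f,\varphi)|\le C\|\varphi'\|_\infty(1+M_0+M_2)^2 .
\]
Thus $\int\varphi\,\rd f_t$ is locally Lipschitz in $t$, uniformly in $\varepsilon$, for $\varphi\in C_c^1(0,\infty)$. Along a subsequence $\varepsilon\to0$, the approximate solutions converge vaguely for every $t$, and so do the approximate equilibria. The bounds on $M_0+M_2$ show that the limits have mass $\rho$.

For $\varphi(x)=e_x(s)$ we have $\|(\Pi\varphi-\varphi)'\|_\infty\to0$. The two integrands in $\cQ(\cdot,\varphi)$ are continuous, and they are bounded by $C(xy)^{1/2}/(\chi(x)\chi(y))$ and $Cx^\gamma$. In each variable these bounds vanish at $0$ and grow more slowly than the square. So the limits satisfy \eqref{CCF}.
\end{proof}

\section{A Universality Result}\label{S6}

We return to \eqref{CF} and show that Assumption~\ref{AF} cannot be omitted from Theorem~\ref{main}, whichever positive kernel is used. In the construction, $b_{n,j}$ is the expected number of parts of size $n$ in a random partition of $j$, so the fragmentation law is physically realisable.

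\begin{theorem}\label{univ}
Let $k_{n,j}=k_{j,n}$ be independent of $t$, with $0<k_{n,j}\le\bar k(nj)^{1/2}$. Let $\rho,\varepsilon_0>0$ and $\Omega=[1,2]^d$, and let $V:\Omega\to\RR^d$ be continuous. There are fragmentation coefficients satisfying Assumption~\ref{A0} with $\gamma=1$, sizes $n_1,\dots,n_d$ and constants $A,\tau>0$ with the following property. For each $\mathring x\in\Omega$ there are a solution $u$ of mass $\rho$ and a curve $\xi\in C^1([0,\infty),\RR^d)$ such that
\[
|\xi(0)-\mathring x|\le\varepsilon_0,\qquad|Au_{n_i}(\tau t)-\xi_i(t)|\le\varepsilon_0\quad\text{for all }i\text{ and }t\ge0,
\]
and $|\xi'(t)-V(\xi(t))|\le\varepsilon_0$ whenever $\xi([0,t])\subset\Omega$.
\end{theorem}

\begin{corollary}
For every such kernel and every mass, there is a fragmentation law satisfying Assumption~\ref{A0} for which some solution of that mass does not converge as $t\to\infty$. For every $M\in\NN$ there is also a law for which $M$ solutions of that mass stay a fixed positive distance apart for all time.
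\end{corollary}

\begin{proof}
For the first claim let $d=2$, and let $V$ be given by $r'=r(\frac14-r)$, $\vartheta'=1$ in polar coordinates about the centre of $\Omega$. Let $\mathring x$ lie on the circle $r=\frac14$. For small $\varepsilon_0$ the curve $\xi$ stays in the annulus $\frac18\le r\le\frac38$ and winds around it for ever. For the second claim let $d=1$ and $V(x)=\sin(2\pi Mx)$, and start at the $M$ stable zeros of $V$.
\end{proof}

The idea of imitating a polynomial vector field by reactions with fast intermediates and an abundant fuel goes back to Korzukhin \cite{Kor}. Here the collision rates are prescribed, a cluster remembers nothing but its size, and the spent fuel has to be recycled.

\begin{proof}[Proof of Theorem~\ref{univ}]
\emph{Step 1: the long-lived sizes.} Approximate $V_i/x_i$ by polynomials. This gives an integer $D\ge3$ and a field $P_i(x)=\sum_\alpha p_{i,\alpha}x^\alpha$ with $|P-V|\le\varepsilon_0/3$ on $\Omega$. The sum runs over multi-indices with $1\le|\alpha|\le D-1$, and $p_{i,\alpha}=0$ unless $\alpha_i\ge1$.

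Let $N=D^m$ and $W=\{1,D,\dots,D^m\}$. Choose $n_1,\dots,n_d<N$ successively so that none of $n_i,2n_i,\dots,Dn_i$ is a sum of at most $2D$ terms $\pm\sigma$ with $\sigma\in W\cup\{n_1,\dots,n_{i-1}\}$. At each step at most $D(2m+2d+1)^{2D}$ values are excluded, so this is possible for large $m$. Put $S=W\cup\{n_1,\dots,n_d\}$.

A \emph{decomposition} of $j$ is a vector $\beta\in\NN_0^S$ with $\sum_\sigma\sigma\beta_\sigma=j$; it has $|\beta|$ parts. Two decompositions of $j$ with at most $D$ parts contain each $n_i$ equally often, by the choice of the $n_i$. By the uniqueness of expansions in base $D$,
\begin{equation}\label{unique}
\text{they coincide, unless they are $D\delta_w$ and $\delta_{Dw}$ with $w\in W\setminus\{N\}$.}
\end{equation}
Let $\ell(j)$ be the least number of parts in a decomposition of $j$, so that $\ell(i+j)\le\ell(i)+\ell(j)$. If $\ell(j)\le D$, the minimal decomposition $\beta(j)$ is unique. The sizes
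\[
j_\alpha=\sum_i\alpha_in_i+(D-|\alpha|)N
\]
are distinct, and $\ell(j_\alpha)=D$. Define $c_j>0$ for $\ell(j)\le D$ by $c_j=1$ on $S$ and
\begin{equation}\label{cj}
2jc_j=\sum_{i:\ \ell(i)+\ell(j-i)=\ell(j)}k_{i,j-i}\,c_ic_{j-i}\qquad\text{for }j\notin S .
\end{equation}

\emph{Step 2: the fragmentation law.} Let $F\ge2d$ and $\varepsilon\in(0,1)$ be parameters. Set $a_j=j/\varepsilon$ for $j\notin S$ and $a_j=\varepsilon^D$ for $j\in S\setminus\{1\}$. A $j$-mer with $2\le\ell(j)\le D$ breaks into the parts of $\beta(j)$. All other clusters break into monomers.

For $j=j_\alpha$ the outcome is modified by at most one of $d$ exclusive events. The $i$th event has probability
\[
\frac{\mu\,|p_{i,\alpha}|}{j_\alpha c_{j_\alpha}F^{D-|\alpha|}},
\]
where $\mu>0$ is fixed so small that these probabilities add up to at most $1$ for all $F\ge1$. If $p_{i,\alpha}>0$, the event replaces one part $N$ by one part $n_i$ and monomers. If $p_{i,\alpha}<0$, it replaces one part $n_i$ by monomers. All fragments have sizes in $S$, and Assumption~\ref{A0} holds with $\gamma=1$ and $\kappa=1-1/(DN)$.

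Let $u$ be a solution of mass $NF$ whose initial value is supported on $\{n_1,\dots,n_d,N\}$ and satisfies $u_{n_i}(0)=\mathring x_i$. Below, the constants in $O(\cdot)$ may depend on $F$, but not on $\varepsilon$, $t$ or $\mathring x$.

\emph{Step 3: reduction to $S$.} Put $Z_{p,r}=\sum_{\ell(j)\ge r}j^pu_j$. Since $a_j\ge j$ outside the finite set $S$, \eqref{Mp} gives $Z_{p,1}=O(1)$ for all $p$. For $r\ge2$ we have $Z_{p,r}(0)=0$ and
\[
Z_{p,r}'\le-\varepsilon^{-1}Z_{p,r}+2^p\bar k\sum_{q=1}^{r-1}Z_{p+1,q}Z_{p+1,r-q}.
\]
Induction on $r$ yields $Z_{p,r}=O(\varepsilon^{r-1})$ for each $p$ and $r$.

Consider $y=\sum_{\ell(j)\le D}u_j\beta(j)\in\RR^S$. Then $y_\sigma=u_\sigma+O(\varepsilon)$ and
\begin{equation}\label{ymass}
0\le NF-\sum_{\sigma\in S}\sigma y_\sigma=O(\varepsilon^D).
\end{equation}
Mergers with $\ell(i)+\ell(j)>D$, and break-ups with $\ell(j)=1$ or $\ell(j)>D$, contribute $O(\varepsilon^{D-1})$ to $y'$. By \eqref{unique}, only two other kinds of event change $y$. These are the modified break-ups of $j_\alpha$, and the mergers of $qw$ with $(D-q)w$, where $0<q<D$ and $w\in W\setminus\{N\}$. Each such merger changes $y$ by $\delta_{Dw}-D\delta_w$. In particular $y'=O(\varepsilon^{D-2})$.

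We claim that, for $\ell(j)\le D$,
\begin{equation}\label{qss}
R_j:=\varepsilon^{1-\ell(j)}u_j-c_jy^{\beta(j)}=O\bigl(\varepsilon+e^{-t/\varepsilon}\bigr).
\end{equation}
This is true for $\ell(j)=1$. Suppose it holds for all smaller values of $\ell$. The pairs in \eqref{cj} satisfy $\beta(i)+\beta(j-i)=\beta(j)$. All other coagulation terms in the equation for $u_j$ are $O(\varepsilon^{\ell(j)-1})$. Hence $\varepsilon R_j'=-jR_j+O(\varepsilon+e^{-t/\varepsilon})$. Since $j\ge2$ and $R_j(0)=O(1)$, \eqref{qss} follows.

Let $x_i=y_{n_i}$ and $t\ge t_\varepsilon:=\varepsilon\log(1/\varepsilon)$. Inserting \eqref{qss} into the rates of the events above, we obtain
\begin{equation}\label{slow}
\varepsilon^{2-D}x_i'=\mu\sum_\alpha p_{i,\alpha}x^\alpha\Bigl(\frac{y_N}F\Bigr)^{D-|\alpha|}+O(\varepsilon).
\end{equation}

\emph{Step 4: the fuel is not used up.} By \eqref{ymass}, $y_N\le F$. For $t\ge t_\varepsilon$, and as long as $x$ stays in $\Omega$, we find in the same way
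\begin{align*}
\varepsilon^{2-D}y_1'&\le C_0-Dr_1y_1^D+O(\varepsilon),\\
\varepsilon^{2-D}y_{Dw}'&=r_wy_w^D-Dr_{Dw}y_{Dw}^D+O(\varepsilon)\qquad(w\in W,\ Dw<N).
\end{align*}
Here $C_0$ and $r_w=\frac12\sum_{q=1}^{D-1}k_{qw,(D-q)w}\,c_{qw}c_{(D-q)w}>0$ do not depend on $F$ or $\varepsilon$. If $\varepsilon$ is small, depending on $F$, then the error terms and the values $y_w(t_\varepsilon)$, $w\in W\setminus\{N\}$, are at most $1$. By induction on $w$, these $y_w$ remain bounded by a constant independent of $F$ and $\varepsilon$. By \eqref{ymass}, so does $F-y_N$.

We now fix $F$ so large that the sum in \eqref{slow}, as a vector, differs from $P(x)$ by at most $\varepsilon_0/3$. For sufficiently small $\varepsilon$, the curve
\[
\xi(t)=x\bigl(t_\varepsilon+\varepsilon^{2-D}t/\mu\bigr)
\]
satisfies $|\xi(0)-\mathring x|\le\varepsilon_0$, and $|\xi'-V(\xi)|\le\varepsilon_0$ until it leaves $\Omega$. Moreover $|x_i-u_{n_i}|\le\varepsilon_0$ at all times.

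Finally, put $A=NF/\rho$. The function $t\mapsto A^{-1}u(t_\varepsilon+t/A)$ has mass $\rho$ and solves \eqref{CF} with $a_j$ replaced by $a_j/A$. It has the stated properties with $\tau=A\varepsilon^{2-D}/\mu$.
\end{proof}

\end{document}
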